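\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zh}{\hat{\Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
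\DeclareMathOperator{\ch}{ch}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Twisted $L$-values of abelian surfaces]{Integrality and non-vanishing of twisted $L$-values of modular abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the central values of all Dirichlet twists of the $L$-function of a modular abelian surface over $\Q$, multiplied by the square of a Gauss sum and divided by one of two fixed periods, are algebraic integers. As applications, we construct $p$-adic $L$-functions with the predicted growth at non-ordinary primes, and we prove non-vanishing theorems for twists by characters of fixed order. The proof rests on an integrality theorem for pushforwards of weight one Eisenstein series from Humbert surfaces to the coherent cohomology of a Siegel threefold of fixed level.
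\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the central values $L(A,\chi,1)$, where $A$ is a modular abelian surface over $\Q$ and $\chi$ runs through the Dirichlet characters. We bound their denominators uniformly in $\chi$, and use this bound both to interpolate them $p$-adically and to show that many of them are non-zero.

\subsubsection*{Integrality}
The twisted $L$-values of an elliptic curve are sums of modular symbols, and these lie in a lattice \cite{Man72}. Shalika periods play a similar role for cohomological symplectic representations of $\GL_{2n}$ \cite{AG94,DJR20}. The automorphic representation of an abelian surface is not cohomological, so these methods do not apply to it. It does occur in the coherent $H^2$ of a Siegel threefold, and Piatetski-Shapiro's integral can be read as a cup product there \cite{Har04,LPSZ21}. Combined with the non-vanishing theorem of Radziwi{\l}{\l} and Yang \cite{RY23}, this proves algebraicity \cite[Theorem 3.1.6]{LZ21}. However, the level of the data in the integral grows with the conductor of $\chi$, and the argument gives no uniform bound on denominators.

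Our main result is that there are periods $\Omega^\pm\in\C^\times$ such that
\[ \tau(\chi)^2L(A,\bar\chi,1)/\Omega^{\chi(-1)}\in\Z[\chi] \]
for \emph{every} primitive character $\chi$. No prime is inverted, and the conductor of $\chi$ need not be prime to that of $A$. See Theorem \ref{thm:int}. To prove this we keep the threefold fixed, and let the conductor $m$ of $\chi$ enter only through a Humbert surface of discriminant $m^2$ and an Eisenstein series on it. The Eisenstein series has large denominators. We show that they are cancelled by the different of the Humbert surface, so that its pushforward is integral.

\subsubsection*{$p$-adic $L$-functions}
Perrin-Riou's conjectures \cite{PR95} predict a $p$-adic $L$-function of order $v_p(\alpha\beta)$ for a pair $\alpha,\beta$ of Frobenius eigenvalues at a good prime. In the ordinary case this is the subject of \cite{LPSZ21,LZ21}. The finite-slope construction of Graham and Rockwood \cite{GR24} requires weights at least $3$, which excludes abelian surfaces. In Theorem \ref{thm:padic} we prove the predicted growth at every good prime. In particular, at each prime of $p$-rank one we obtain $p$-adic $L$-functions of order $\frac12$, determined by their interpolation property.

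\subsubsection*{Twists of fixed order}
Kriz and Nordentoft \cite{KN23}, extending \cite{FKK12}, used modular symbols to produce non-vanishing twists of fixed order for elliptic curves. Fischer and Nordentoft \cite{FN26} study the conditions needed for this method in higher rank. Our integrality theorem makes it applicable to abelian surfaces. For example, if $L(A,1)\ne0$ and the mod $3$ representation of $A$ is surjective, then $L(A,\chi,1)\neq0$ for $\gg x/(\log x)^{1-\delta}$ cubic characters of conductor at most $x$, for some $\delta>0$. Theorem \ref{thm:order} treats general orders, and includes a statement valid for every modular $A$. The theorem of \cite{RY23} gives no control over the order of the character. As far as we know, infinitely many non-vanishing cubic twists were not previously known for any abelian surface with geometric endomorphism ring $\Z$.

\subsubsection*{Remark}
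We do not compare $\Omega^\pm$ with the N\'eron periods of $A$. At a supersingular prime we have $v_p(\alpha\beta)=1$, so interpolation and growth do not single out a locally analytic distribution; there we construct only a distribution on locally constant functions.

\section{General conventions}

Let $e$ be the character of $\A/\Q$ with $e(x)=\exp(2\pi ix)$ on $\R$. We give $\Z_p$ and $\Z_p^\times$ volume $1$ for $dx$ and $d^\times x$ respectively. We write $J_i(m)$ for the number of elements of order $m$ in $(\Z/m)^i$. A Dirichlet character $\chi$ is identified with the character of $\A^\times/\Q^\times\R_{>0}$ restricting to $\chi$ on $\Zh^\times$; thus $\chi_p(p)=\bar\chi(p)$ at unramified primes. The Gauss sum of a primitive $\chi$ is $\tau(\chi)=\prod\tau_p(\chi)$, taken over the ramified primes, where $\tau_p(\chi)=\int_{p^{-c}\Z_p^\times}e(-x)\chi_p(x)\,dx$ and $p^c$ is the conductor of $\chi_p$. For each $p$ we fix an embedding $\bar\Q\to\bar\Q_p$.

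Let $G=\GSp_4$, defined by $\sm01{-1}0$, act on row vectors $v=(x_1,x_2,y_1,y_2)$. Put $v_i=(x_i,y_i)$, and let $H=\GL_2\times_{\GL_1}\GL_2\subset G$, with $h_i$ acting on $v_i$. For a symmetric matrix $x$ put $n(x)=\sm1x01$. For scalars, put $n_2(x)=n(\diag(0,x))$, let $\bar n_2(x)$ be its transpose, and set
\begin{gather*}
n_0(y)=\diag\left(\sm1y01,\sm10{-y}1\right),\qquad t(a)=\diag(a,1,1,a),\\
d(a)=\diag(a,1,a^{-1},1),\qquad w(u)=\diag(u,u,1,1).
\end{gather*}
For $m\ge1$ we regard $\eta_m=n_0(1)d(m)$ and $g_m=w(m)^{-1}\eta_m$ as elements of $G(\A_f)$.

Let $A/\Q$ be an abelian surface of conductor $N$, with $L(A,s)=\sum a_nn^{-s}=\prod P_p(p^{-s})^{-1}$. We put $L(A,\chi,s)=\sum a_n\chi(n)n^{-s}$; superscripts indicate omitted Euler factors. For primitive $\chi$ we write
\[ \cL(\chi)=\tau(\chi)^2L(A,\bar\chi,1). \]
We assume throughout that $A$ is \emph{modular}. By this we mean that $L(A,s)=L(\Pi,s-\frac12)$, factor by factor, for a cuspidal representation $\Pi$ of $\GL_4(\A)$ of symplectic type, whose parameter at infinity is two copies of that of a weight $2$ modular form. This is known for a large class of surfaces with surjective mod $3$ representation \cite{BCGP25}. Then $\Pi$ is the transfer of a globally generic cuspidal representation $\pi$ of $G(\A)$ with trivial central character \cite{GT11,GT19}.

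\begin{theorem}[\cite{RY23}]\label{thm:RY}
For each $f\ge1$ there are infinitely many primitive characters $\psi$ of either parity, with conductor prime to $f$, such that $L(A,\psi,1)\ne0$.
\end{theorem}

\section{Bessel periods}

\subsection{Whittaker models}
We form Whittaker functions for the maximal unipotent subgroup generated by the $n(x)$ with $x_{22}=0$, the $n_0(y)$ and the $\bar n_2(x)$. The character takes the values $e(x_{12})$, $1$ and $e(-x)$ on these. Let $W_p$ be the paramodular new vector in the Whittaker model of $\pi_p$. It is fixed by the $\Z_p$-points of the Klingen parabolic, which contain the second copy of $\SL_2(\Z_p)$ in $H$. By \cite[Theorem 7.5.4]{RS07} it can be scaled so that
\[ \textstyle\sum_{i\ge0}W_p(t(p^i))p^{2i}T^i=P_p(T)^{-1}. \]

For $\varphi\in\pi$ let $\varphi^\flat(g)=\int\varphi(n(x)g)e(-x_{12})\,dx$, the integral being over symmetric matrices with entries in $\A/\Q$. Suppose that the finite part of $\varphi$ is the new vector. Novodvorsky's unfolding \cite{Nov79}, evaluated at the centre, gives
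\begin{equation}\label{eq:nov}
\int_{\A^\times/\Q^\times}\varphi^\flat(t(a)g)\chi(a)\,d^\times a=B_\infty(g_\infty)\,L^\Sigma(A,\bar\chi,1)\prod_{p\in\Sigma}B_p(g_p)
\end{equation}
for any large finite set of primes $\Sigma$, where
\[ B_v(g)=\iint W_v(t(a)n_2(x)g)\,\chi_v(a)|a|^{-1}\,dx\,d^\times a. \]
These integrals converge absolutely. At finite places this follows from the Jacquet--Shalika bound for $\Pi_p$. At infinity it follows from the estimates for tempered Whittaker functions \cite[\S15.2]{Wal92}: $W_\infty(t(a)n_2(x)g)$ is $O(|a|^{3/2-\epsilon})$, and decreases rapidly as $|a|$ or $|x|$ tends to infinity.

\subsection{The finite places}
Let $p\nmid N$, and write
\[ P_p(T)=(1-\alpha T)(1-\beta T)(1-\tfrac p\alpha T)(1-\tfrac p\beta T)=1-s_1T+s_2T^2-ps_1T^3+p^2T^4. \]
Let $R_p(T)=\prod(1-\lambda T)$, where $\lambda$ runs over $\alpha\beta$, $p\alpha/\beta$, $p\beta/\alpha$ and $p^2/\alpha\beta$. By the Casselman--Shalika formula, $\ch(i,j)=p^{2i+3j}W_p(t(p^i)d(p^j))$ is zero unless $i,j\ge0$, and is then the irreducible character of highest weight $\alpha^i(\alpha\beta)^j$. Summing the geometric series in Weyl's formula gives
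\begin{equation}\label{eq:weyl}
\sum_{i,j}\ch(i,j)T_1^iT_2^j=\frac{(1+pT_2)(1+p^2T_1^2T_2)-ps_1T_1T_2}{P_p(T_1)R_p(T_2)}.
\end{equation}
For any prime $p$, define
\[ b_p(l,n)=J_1(p^n)\,p^{2l+2n}B_p(w(p^l)\eta_{p^n}). \]

\begin{lemma}\label{lem:local}
Let $\chi_p$ have conductor $p^c$. If $c=0$, put $z=\chi_p(p)$ and $\sigma=z+z^{-1}$.
\begin{enumerate}
\item For every $p$, we have $b_p(0,c)=\tau_p(\chi)^2$ if $c\ge1$, and $b_p(0,0)=P_p(z/p)^{-1}$ if $c=0$.
\item If $p\nmid N$ and $n\ge c\ge1$, then $b_p(l,n)=\tau_p(\chi)^2\ch(l,n-c)$ for $l\geq 0$.
\item If $p\nmid N$, $c=0$ and $n\ge1$, then, with $G_j=\sum_i\ch(i,j)(z/p)^i$,
\[ b_p(0,n)=(1-p^{-1})(G_n-pz^{-2}G_{n-1})+pz^{-2}\ch(0,n-1). \]
\item If $p\nmid N$ and $c=0$, then $P_p(T)\sum_lb_p(l,1)T^l$ is equal to $b_p(0,0)$ times
\[ \sigma^2-s_1\sigma+s_2-p-1+(p-1)\big((\sigma-s_1)T+pT^2\big). \]
\end{enumerate}
\end{lemma}

\begin{proof}
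We have $n_2(x)w(u)=w(u)n_2(x/u)$, and $t(a)w(u)=t(a/u)d(u)$ modulo the centre. Also
\begin{equation}\label{eq:comm}
n_2(x)n_0(y)=n_0(y)\,n\sm{xy^2}{-xy}{-xy}0\,n_2(x).
\end{equation}
Hence
\[ B_p(w(u)\eta_{p^n})=\chi_p(u)\iint e(-ux)\,W_p(t(a)d(up^n)n_2(x))\,\chi_p(a)|a|^{-1}dx\,d^\times a. \]
For $x\in\Z_p$ the factor $n_2(x)$ can be dropped. For $x\notin\Z_p$, the Iwasawa decomposition in $\SL_2$ shows that the Whittaker value is $e(-a/x)W_p(t(a/x^2)d(up^nx))$.

Let $c\ge1$ and $u=p^l$. The range $x\in\Z_p$ contributes zero. On its complement put $a=xy$. The integrals over the unit parts of $ux$ and $y$ are Gauss sums, and they vanish unless both elements have valuation $-c$. This leaves
\[ \tau_p(\chi)^2p^{-2c}J_1(p^c)^{-1}W_p(t(p^l)d(p^{n-c})), \]
which proves (2) and the first half of (1).

Let $c=0$ and $u=1$. The integral over $a$ depends only on $|x|$, so the range $v_p(x)\le-2$ contributes zero. If $n=0$ then so does $v_p(x)=-1$, and the second half of (1) follows. In case (3), the range $x\in\Z_p$ gives $p^{-3n}G_n$, and $v_p(x)=-1$ gives $-z^{-2}p^{1-3n}\big(G_{n-1}-\frac p{p-1}\ch(0,n-1)\big)$.

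For (4) we use Andrianov's identity \cite{And74,Sug85}, which says that
\begin{equation}\label{eq:and}
\textstyle\sum_lb_p(l,0)T^l=b_p(0,0)\,(1-\sigma T+T^2)/P_p(T).
\end{equation}
The Hecke operator $T(p)$ has eigenvalue $ps_1$. Up to the centre and left multiplication by integral $n(x)$, its cosets are represented by $w(p)$ ($p^3$ times), by $w(p^{-1})$ (once), and by $t(p)$, $t(p^{-1})$ and $t(b)w(p^{-1})\eta_p$ for $b\in(\Z/p)^\times$ ($p$ times each). So for $l\ge0$,
\[ s_1b_p(l,0)=b_p(l+1,0)+p\,b_p(l-1,0)+\sigma b_p(l,0)+b_p(l-1,1), \]
where the terms with first argument $-1$ vanish. Multiplying by $T^l$, summing, and using \eqref{eq:and} gives (4).
\end{proof}

\subsection{The infinite place}\label{sec:arch}
We label $K$-types so that holomorphic forms of weight $k$ have type $(k,k)$. The restriction of $\pi_\infty$ to $\mathrm{Sp}_4(\R)$ is a sum of two large limits of discrete series. One of them has minimal $K$-type $(0,-2)$, and its other $K$-types differ from this by sums of $(2,0)$, $(-1,-1)$ and $(0,-2)$. In particular it does not contain $(0,0)$, $(1,-1)$ or $(-2,-2)$.

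Each vector of $\pi_f$ therefore gives a $G(\Q)^+$-invariant $(0,1)$-form $\operatorname{tr}(F(\tau,g)\,d\bar\tau)$. Here $\tau$ lies in Siegel's half space, $g\in G(\A_f)$, and $F$ is a symmetric matrix. With $Y=\operatorname{Im}\tau$, the entries of $Y^{1/2}FY^{1/2}$ are the values of three automorphic forms at $n(\operatorname{Re}\tau)\diag(Y^{1/2},Y^{-1/2})g$. From now on $\varphi$ denotes the off-diagonal one, which has weight $(-1,-1)$. The absence of the types $(0,0)$ and $(1,-1)$ means that
\begin{equation}\label{eq:del}
\sum_{j,k}\frac{1+\delta_{ij}}2\,Y_{jk}\frac{\partial F_{kl}}{\partial\tau_{ij}}=0\qquad(1\le i,l\le2).
\end{equation}
The absence of $(-2,-2)$ means that the $(0,2)$-form of weight one
\begin{equation}\label{eq:form}
\frac1{\det Y}\Big(F_{22}\frac\partial{\partial\bar\tau_{11}}-F_{12}\frac\partial{\partial\bar\tau_{12}}+F_{11}\frac\partial{\partial\bar\tau_{22}}\Big)\mathbin{\lrcorner}\,d\bar\tau_{11}\wedge d\bar\tau_{12}\wedge d\bar\tau_{22}
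\end{equation}
is $\bar\partial$-closed. The next result is close to formulae of Moriyama \cite{Mor04}; we give a direct proof.

\begin{prop}\label{prop:arch}
There is a function $c$ on $G(\A_f)$ such that, for $u\in\R_{>0}$,
\[ \int_0^\infty\varphi^\flat(t(a)w(u)g)\,d^\times a=c(g)\,u^2K_0(2\pi u). \]
Put $c_\chi(g)=\int_{\Zh^\times}c(t(a)g)\chi(a)\,d^\times a$. If the finite part of $\varphi$ is the new vector, then
\[ \textstyle c_\chi(g)=c_\infty L^\Sigma(A,\bar\chi,1)\prod_{p\in\Sigma}B_p(g_p), \]
where $c_\infty$ is non-zero and depends only on $\chi(-1)$.
\end{prop}

\begin{proof}
Take the Fourier coefficient of the $(0,1)$-form and integrate it over $t(\R_{>0})$. Write the resulting matrix as $\exp(2\pi i\bar\tau_{12})\sm{f_1}{f_0}{f_0}{f_2}$, where the $f_i$ are real-analytic functions of $Y=\sm{y_1}yy{y_2}$. Then $f_0$, $y_1f_1$ and $y_2f_2$ depend only on $y$ and $u=\sqrt{y_1y_2}$. On $y=0$ they decrease rapidly as $u\to\infty$, by cuspidality. Write $\partial_i=\partial/\partial y_i$, $f'=\partial f/\partial y$ and $\theta=u\,\partial/\partial u$. From \eqref{eq:del} we get
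\begin{align*}
2y_1\partial_1f_1+y_2f_0'+y(2\partial_1f_0+f_1')&=0,\tag{i}\\
y_1f_1'+2y_2\partial_2f_0+y(f_0'+2\partial_2f_1)&=0,\tag{ii}
\end{align*}
and the same equations with the indices $1,2$ exchanged. From \eqref{eq:form} we get
\begin{equation*}
\partial_1f_2+\partial_2f_1-f_0'-4\pi f_0-(y_1f_1+y_2f_2+2yf_0)/\det Y=0.\tag{iii}
\end{equation*}
On $y=0$ these give, in turn,
\[ (\theta-2)(y_if_i)=-u^2f_0',\qquad y_if_i'=-\theta f_0,\qquad f_0'=-2\pi f_0. \]
Differentiating (i) and (iii) in $y$ and then putting $y=0$ gives
\[ u^2f_0''=(\theta-2)\theta f_0,\qquad(\theta-2)\theta f_0+u^2f_0''+4\pi u^2f_0'+2f_0=0. \]
Hence $(\theta-1)^2f_0=4\pi^2u^2f_0$. The rapidly decreasing solutions are the multiples of $uK_0(2\pi u)$, and the integral in the statement is $uf_0$. This proves the first assertion.

Suppose $f_0$ vanishes on $y=0$. Then $y_if_i$ is a multiple of $u^2$ there, hence zero. Near $y=0$ the equations (i) and (ii) can be solved for $f_0',f_1',f_2'$. So all $y$-derivatives vanish along $y=0$, and the $f_i$ vanish identically.

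By Theorem \ref{thm:RY} and Lemma \ref{lem:local}(1), the finite part of \eqref{eq:nov} is not identically zero for some $\chi$ of each parity. Thus $B_\infty(w(u))=c_\infty u^2K_0(2\pi u)$ for some $c_\infty$. If $c_\infty=0$, the previous paragraph shows that $B_\infty$ vanishes on $G(\R)^+$, and hence on $G(\R)$ by equivariance under $t(-1)$. Now use $B_\infty(n_0(y)g)=0$, the relation \eqref{eq:comm}, and Fourier inversion in $x$. We find that $\int W_\infty(t(a)g)\chi_\infty(a)|a|^{-1}d^\times a=0$ for all $g$. Replacing $g$ by $\bar n_2(x)g$ and inverting again gives $W_\infty=0$, which is absurd.
\end{proof}

\section{Pushforward from Humbert surfaces}

\subsection{Shimura varieties}
Let $M$ be a multiple of $12$, and $K(M)\subset G(\Zh)$ the principal congruence subgroup. Let $X/\Q$ be the moduli space of principally polarised abelian surfaces $\cA$ with level $K(M)$ structure. Let $\bar X$ be a smooth projective toroidal compactification with boundary $D$, and $\omega$ the determinant of the Hodge bundle. We normalise the action of $G(\A_f)$ so that an isogeny $\rho$ which multiplies polarisations by $m$ acts on $\omega$ as $m^{-1}\rho^*$. This map preserves the Hodge metric, so the action corresponds to right translation on unitary automorphic forms.

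By \cite{Har90}, the form \eqref{eq:form} defines a class $[\varphi]\in H^2(\bar X,\omega(-D))\otimes\C$ whenever $K(M)$ fixes $\varphi$. In the direct limit of these spaces $\pi_f$ occurs with multiplicity one, and this constituent is defined over $\Q$. (This follows from \cite{Har90,Su18,GT19}; for our weight see \cite[\S3.1]{LZ21} and \cite{HP23}.) We rescale the vector at infinity so that the class of the new vector is defined over $\Q$.

Put $\kappa_0=\diag(-1,1)$. Then
\[ \Zh^4g_m^{-1}=\{v\in\Zh^4:v_2\equiv v_1\kappa_0\bmod m\}. \]
It follows that $U_m=H(\A_f)\cap g_mK(M)g_m^{-1}$ is given by
\[ U_m=\{h\in H(\Zh):h_1\equiv1\bmod M,\ \ h_2\equiv\kappa_0h_1\kappa_0\bmod mM\}. \]
Its index in $H(\Zh)$ is $|\GL_2(\Z/M)|\cdot mMJ_2(mM)$. Let $Y_m/\Q$ be the moduli space of pairs of elliptic curves $(E_1,E_2)$ with level $U_m$ structure. Translation by $g_m$ gives a finite map $\iota_m\colon Y_m\to X$, whose image lies over the Humbert surface of discriminant $m^2$. Maps of this kind also underlie the Euler system of \cite{LSZ22}.

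There is an isogeny $\rho\colon E_1\times E_2\to\iota_m^*\cA$ whose kernel is the graph of the isomorphism $E_1[m]\to E_2[m]$ defined by $\kappa_0$. We identify $\iota_m^*\omega$ with $\omega_H=\omega_{E_1}\otimes\omega_{E_2}$ by $m^{-1}\rho^*$, and $\omega_H^2$ with $\Omega^2_{Y_m}$ by Kodaira--Spencer. Let $E$ be a section of $\omega_H$ which is holomorphic at the cusps, and let $\eta\in H^2(\bar X,\omega(-D))$. We put
\[ \langle\eta,E\rangle_m=\Tr_{\bar Y_m}(\iota_m^*\eta\cup E), \]
where $\bar Y_m$ is a smooth compactification mapping to $\bar X$. This is the Serre duality pairing of $\eta$ with the pushforward $\iota_{m,*}E\in H^1(\bar X,\omega^2)$.

\subsection{Eisenstein series}
For a Schwartz function $\Phi$ on $\A_f^4$, put
\[ E^\Phi(h,s)=|\det h|^s\sum_{v\in\Q^4,\ v_1\ne0,\ v_2\ne0}\Phi(vh_f)\,j_s(v_1h_{1,\infty})\,j_s(v_2h_{2,\infty}), \]
where $j_s(x,y)=(xi+y)^{-1}|xi+y|^{1-s}$. This continues analytically to $s=1$. Its value $E^\Phi$ there is a sum of products of Hecke's weight one Eisenstein series. Those series are algebraic functions of an elliptic curve with a torsion point \cite[\S3]{Kat04}, so $E^\Phi$ is a section of $\omega_H$ defined over $\Q$ if $\Phi$ is $\Q$-valued. For $\Phi$ with values in a number field we regard that field as a ring of coefficients, tensored over $\Q$.

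\subsection{Mazur--Tate elements}
Fix a non-trivial primitive character $\psi$, of conductor $f$, and put $\epsilon=-\psi(-1)$. Fix a finite set $S$ of primes containing the divisors of $6Nf$. Let $\varphi_\psi$ be obtained from the new vector by applying, at each $p\in S$, the operator
\[ \sum_{x\in(\Z/p^c)^\times}\psi_p(x)\,n_2(x/p^c)\quad\text{if }p^c\,\|\,f,\ c\ge1,\qquad\qquad1-\frac1p\sum_{x\in\Z/p}n_2(x/p)\quad\text{if }p\nmid f. \]
Choose $M$ divisible by $12f$, with $S$ as its set of prime divisors, so that $K(M)$ fixes all the translates involved. Let $\zeta\in\cO(Y_m)$ be the Weil pairing of the given basis of $E_1[f]$. Then $g_\psi=\sum_{b\bmod f}\zeta^b\otimes\psi(b)$ is a fixed non-zero multiple of the function $\psi(\det h)$.

For $z\in(\Z/M)^\times$ and $a\in(\Z/mM)^\times$, let $\Phi_{z,a}$ be the characteristic function of
\[ \{v\in\Zh^4:v_1\equiv(0,z)\bmod M,\ \ v_1\text{ has order }m\text{ modulo }m,\ \ v_2\equiv av_1\kappa_0\bmod mM\}. \]
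It is invariant under $U_m$.

\begin{defn}
For a function $\gamma\colon(\Z/m)^\times\to\bar\Q$, put $\Phi_\gamma=\sum_{z,a}\gamma(a)\psi(az^2)^{-1}\Phi_{z,a}$ and
\[ \Theta_m(\gamma)=\Theta^\psi_m(\gamma)=\frac{J_1(m)}{J_1(mM)}\,\big\langle[\varphi_\psi],\,g_\psi E^{\Phi_\gamma}\big\rangle_m\in\bar\Q. \]
\end{defn}

By construction, $\sigma(\Theta_m^\psi(\gamma))=\Theta_m^{\sigma\psi}(\sigma\gamma)$ for all $\sigma\in\operatorname{Aut}(\C)$.

\begin{prop}\label{prop:period}
There is a constant $C=C(\psi,M)$, non-zero if $L(A,\bar\psi,1)\ne0$, with the following property. Let $\chi$ be a character modulo $m=\prod p^{n_p}$ with $\chi(-1)=\epsilon$. Then
\[ \Theta_m(\chi)=C\,L^{(m)}(A,\bar\chi,1)\prod_{p\mid m,\ p\in S}b_p(0,n_p)\prod_{p\mid m,\ p\notin S}\Big(P_p(T)\sum_lb_p(l,n_p)T^l\Big)\Big|_{T=\bar\psi(p)/p}. \]
\end{prop}

\begin{proof}
In this proof a \emph{constant} is a non-zero number independent of $m$ and $\chi$. The restriction of \eqref{eq:form} to $\tau_{12}=0$ involves only $F_{12}$. So the pairing is a constant times $[H(\Zh):U_m]\,I(1)$, where
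\[ I(s)=\int_{\R_{>0}H(\Q)\backslash H(\A)}\varphi_\psi(hg_m)E^{\Phi_\chi}(h,s)\psi(\det h)\,dh \]
and $H(\Zh)$ has volume $1$. We unfold this for $\operatorname{Re}s\gg0$, following \cite{PS97}.

The vectors in the Eisenstein series form the $H(\Q)$-orbit of $v_0=(0,0,1,1)$. The stabiliser of $v_0$ is $N_H\cdot w(\GL_1)$, where $N_H$ consists of the $n(x)$ with $x$ diagonal. By cuspidality, the constant term of $\varphi_\psi$ along $N_H$ is $\sum_{u\in\Q^\times}\varphi_\psi^\flat(w(u)\,\cdot\,)$. We thus obtain an integral of $\varphi^\flat_\psi$ over $\R_{>0}N_H(\A)\backslash H(\A)$. At each place we write $h=z_1t(z_2/z_1)w(u)k$, with measure $|u|^{-2}d^\times z_1d^\times z_2d^\times u\,dk$. Note that $v_0h=(0,0,z_1,z_2)k$ and $|\det h|=|z_1z_2u|$.

Let $c$ be the function attached to $\varphi_\psi$ by Proposition \ref{prop:arch}. At infinity the range $u>0$ contributes $c(hg_m)\int_0^\infty K_0(2\pi u)u^sd^\times u$. We have $w(-1)=t(-1)\diag(1,-1,1,-1)$, and the last matrix acts on $\varphi_\psi$ by $-1$. So the range $u<0$ contributes the same integral times $\epsilon\,c(t(-1)hg_m)$. In the term involving $\Phi_{z,a}$, replace $h$ by $zt(a)w(m)h$. We find that $I(s)$ is a fixed function of $s$, non-zero at $s=1$, times
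\[ J_1(mM)\,m^{2-s}\int_{N_H(\A_f)\backslash H(\A_f)}c_\chi(w(m)hg_m)\,\Phi_{1,1}(v_0h)\,|\det h|^s\psi(\det h)\,dh. \]
This is an Euler product. Put $T=\bar\psi(p)p^{-s}$.

If $p\nmid mM$, the integrals over $z_1,z_2$ cancel the numerator in \eqref{eq:and}, and the local factor is $B_p(1)/P_p(T)$.

If $p\mid mM$, put $n=n_p$ and $r=v_p(M)$. The support of $\Phi_{1,1}$ at $p$ is the single orbit $v_0U_{m,p}$. Hence the local integral is
\[ J_2(p^r)^{-1}J_2(p^{n+r})^{-1}\int_{\Q_p^\times}c_\chi(w(u)\eta_m)|u|^{s-2}\psi_p(u)\,d^\times u. \]
For $p\notin S$ the integral over $u$ gives $J_1(p^n)^{-1}p^{-2n}\sum_lb_p(l,n)T^l$. For $p\in S$ we use the identity $B_p(w(u)\eta_mn_2(x))=e(ux)B_p(w(u)\eta_m)$. It shows that $B_p(w(u)\eta_m)$ is supported on $u\in\Z_p$, and that the operator defining $\varphi_\psi$ multiplies it by a constant times $\psi_p(u)^{-1}\mathbf 1_{\Z_p^\times}(u)$. So the integral over $u$ gives a constant times $J_1(p^n)^{-1}p^{-2n}b_p(0,n)$.

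At $s=1$ the elementary factors depending on $m$ multiply to
\[ \frac{J_1(m)}{J_1(mM)}\cdot mJ_2(mM)\cdot J_1(mM)\,m\cdot\frac1{J_2(mM)}\cdot\frac1{J_1(m)m^2}=1. \]
The formula follows, with $C$ a constant times $L^S(A,\bar\psi,1)$. Finally, the reciprocal roots of $P_p$ have absolute value at most $\sqrt p$, so omitting the factors in $S$ introduces no zero.
\end{proof}

Combining this with Lemma \ref{lem:local}(1), (2) and (4) gives the following.

\begin{cor}\label{cor:period}
Let $\chi$ be primitive of conductor $m_1$, with $\chi(-1)=\epsilon$. Let $m=m_1m_2$, with $m_2$ squarefree and prime to $m_1M$. Then
\[ \Theta_m(\chi)=C\,\cL(\chi)\prod_{\ell\mid m_2}e_\ell(\chi), \]
where $e_\ell(\chi)\in\bar\Z[1/\ell]$ is congruent to $\chi(\ell)^{-2}P_\ell(\chi(\ell))$ modulo $\ell-1$.
\end{cor}

\section{Integrality of the pushforward}

For a prime $p$, we consider the following condition on $\gamma\colon(\Z/m)^\times\to\bar\Z$.
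\begin{itemize}
\item[$(*_p)$] There are a prime $\ell\ne p$ and a character $\nu$ of $\Z_\ell^\times$, with $\nu\neq\psi_\ell^{\pm1}$ on $\Z_\ell^\times$, such that $\gamma(ab)=\gamma(a)\nu(b)$ for all $b\in\Z_\ell^\times$.
\end{itemize}
It implies that $\Z_\ell^\times$, scaling either $v_1$ or $v_2$, acts on $\Phi_\gamma$ by a non-trivial character, namely $\nu^{-1}\psi_\ell^{-1}$ or $\nu\psi_\ell^{-1}$.

\begin{theorem}\label{thm:bound}
There is an integer $D_0\ge1$, depending only on $A$, $\psi$ and $M$, such that $p^2D_0\Theta_m(\gamma)$ is integral at $p$ whenever $\gamma$ satisfies $(*_p)$. If moreover $\gamma$ is a primitive character modulo $m$, then $D_0\Theta_m(\gamma)$ is integral at $p$.
\end{theorem}

\subsection{Reduction to the ordinary locus}
Let $\cX$ be the normalisation in $X$ of the minimal compactification over $\Z$ of the moduli space of level one \cite{FC90}. Since $12\mid M$, the universal abelian surface extends over the interior $j\colon\cX^\circ\hookrightarrow\cX$. Let $\cF\subset j_*\omega$ be the subsheaf of sections which are cuspidal on the generic fibre. Then $\cF_\Q$ is the direct image of $\omega(-D)=\Omega^3_{\bar X}\otimes\omega^{-2}$. The higher direct images vanish by the Grauert--Riemenschneider theorem, so
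\[ H^2(\cX,\cF)\otimes\Q=H^2(\bar X,\omega(-D)). \]

Fix $p$. Let $M'\ge3$ be the prime-to-$p$ part of $M$, and $Y'$ the smooth moduli scheme over $\Z_{(p)}$ for $H$ of principal level $M'$. Let $R'$ be its semilocal ring at the generic points of the special fibre, and $R$ the normalisation of $R'$ in $Y_m$. The surface $\iota_m^*\cA$ has good reduction over $R$, since it is isogenous to $E_1\times E_2$. Write $\omega_R$ for its module of invariant $2$-forms.

\begin{lemma}\label{lem:crit}
Let $E$ be a section of $\omega_H$ over $Y_m$, holomorphic at the cusps. Suppose that $\Tr_{Y_m/Y'}(m^{-1}\rho^*(s)\cdot E)$ lies in $\omega_H^2\otimes R'$ for every $s\in\omega_R$. Then $\langle\eta,E\rangle_m\in\Z_{(p)}$ for all $\eta\in H^2(\cX,\cF)$.
\end{lemma}

\begin{proof}
Let $\iota\colon\cY\to\cX_{\Z_{(p)}}$ be the normalisation in $Y_m$. This map is finite, and $\cY$ is normal, flat and projective of relative dimension $2$. By duality theory \cite{Hart66}, its relative dualising sheaf $\omega_\cY$ is a reflexive sheaf of rational $2$-forms. It has a trace map $H^2(\cY,\omega_\cY)\to\Z_{(p)}$, compatible with the trace on $\bar Y_m$. So it suffices to show that multiplication by $E$ maps $\cF$ into $\iota_*\omega_\cY$, and this can be checked at the points of codimension one of $\cY$. In characteristic zero it holds because a cuspidal section times $E$ is a regular $2$-form on $\bar Y_m$.

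Let $y$ be a generic point of the special fibre of $\cY$. The closure of its image in $\cX_{\mathbb F_p}$ has dimension $2$, whereas the boundary and the supersingular locus have dimension $1$. So $E_1$ and $E_2$ have good reduction at $y$, and their reductions are not both supersingular. The product of these reductions therefore has only finitely many subgroup schemes of each order. Hence the moduli of $\cA_y$ are algebraic over $\mathbb F_p(j(E_1),j(E_2))$, and the two $j$-invariants must be algebraically independent at $y$. Thus $\cO_{\cY,y}$ is a localisation of $R$. Over $R$, the dualising module consists of the forms $\vartheta$ with $\Tr(R\vartheta)\subset\Omega^2_{R'}=\omega_H^2\otimes R'$. The hypothesis says that $\omega_R\cdot E$ lies in this module.
\end{proof}

\subsection{Traces over Tate curves}
Put $n=v_p(m)$, $r=v_p(M)$ and $k=n+r$, and let $L$ be the prime-to-$p$ part of $mM$. Let $\cO_0$ be the completed localisation at $(p)$ of $W(\bar{\mathbb F}_p)[[q_1^{1/L},q_2^{1/L}]]$, and put
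\[ \cO_1=\cO_0\big[\zeta_{p^k},q_1^{1/p^k},q_2^{1/p^k}\big]. \]
Both are discrete valuation rings. The extension of fraction fields is Galois, with group $\Gamma=\Gamma_0\rtimes(\Z/p^k)^\times$, where $\Gamma_0=(\Z/p^k)^2$ acts on the roots of the $q_i$.

The hypothesis of Lemma \ref{lem:crit} can be tested on the pair of Tate curves over $\cO_0$, with all their level $M'$ structures. The trace becomes a sum over the level $U_m$ structures above the given one, and $\Gamma$ permutes the terms. Each such structure is the translate of the standard one by some $h\in H(\Zh)$. Put
\[ \kappa=h_1\kappa_0h_2^{-1},\qquad j=\min(n,v_p(\kappa_{21})). \]
In the standard coordinates, in which the roots of unity are the points with $x_i=0$, the kernel of $\rho$ is $\{v_2=v_1\kappa\}\subset(\Z/m)^4$. Its intersection with $\mu_{p^n}\times\mu_{p^n}$ is cyclic of order $p^j$. The Tate curves have good ordinary reduction over $\cO_0$, so this intersection is the connected part of the kernel. Therefore, at this point,
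\begin{equation}\label{eq:hodge}
m^{-1}\rho^*(\omega_R)\subset p^{j-n}\,\omega_H\otimes\cO_1.
\end{equation}

\begin{lemma}\label{lem:trace}
Let $x\in\cO_1$ be fixed by the stabiliser $\Gamma_h$ of the level structure. Then $\sum_{\sigma\in\Gamma/\Gamma_h}\sigma x$ lies in $p^{3n-2j-1}\cO_0$. It lies in $p^{3n-2j}\cO_0$ if $j=n$, or if $j<n$ and $x\in(\zeta_p-1)\cO_1$.
\end{lemma}

\begin{proof}
The group $\Gamma_0$ acts on $\kappa$ modulo $p^n$ by $\kappa\mapsto\sm1{-b_1}01\kappa\sm1{b_2}01$. The stabiliser in $(\Z/p^n)^2$ is given by $b_1\kappa_{21}=b_2\kappa_{21}=0$ and $b_2\kappa_{11}=b_1\kappa_{22}$. It has order $p^j$, because $\kappa_{11}$ is a unit if $j>0$. So the size of the $\Gamma_0$-orbit of the level structure is divisible by $p^{2n-j}$.

The ring $\cO_1$ has a basis of monomials over $\cO_0[\zeta_{p^k}]$, on which $\Gamma_0$ acts by distinct characters. The sum of $x$ over the $\Gamma_0$-orbit is thus the size of the orbit times the coefficient $x_0$ of $1$ in $x$. If $\zeta_p-1$ divides $x$, it divides $x_0$.

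It remains to take the trace of $x_0$ from the fixed field of the stabiliser of this orbit. The entry $\kappa_{21}$ modulo $p^n$ is constant on the orbit, and $(\Z/p^k)^\times$ scales it by the cyclotomic character or its inverse. So that field contains $\zeta_{p^{n-j}}$. Finally, for $i\ge1$ the trace from $\Z_p[\zeta_{p^i}]$ to $\Z_p$ has image in $p^{i-1}\Z_p$, and it sends the ideal $(\zeta_p-1)$ into $p^i\Z_p$.
\end{proof}

\subsection{Denominators of the Eisenstein series}
Let $\cO$ be a ring of integers containing the values of $\gamma$ and $\psi$.

\begin{lemma}\label{lem:eis}
Assume $(*_p)$. The value of $4E^{\Phi_\gamma}$ at the point above lies in $p^{j-2n-2r-1}\cO_1\otimes\cO$. If $p\nmid M$ and $\gamma$ is a primitive character, it lies in $p^{j-2n}\cO_1\otimes\cO$, and in $(\zeta_p-1)p^{j-2n}\cO_1\otimes\cO$ when $j<n$.
\end{lemma}

\begin{proof}
For a Schwartz function $\Phi$ on $\A_f^2$, put $\Phi'(x,\xi)=\int\Phi(x,y)e(-y\xi)\,dy$. The weight one series attached to $\Phi$ has $q$-expansion
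\[ -\tfrac12Z(\Phi'(\cdot,0))-\tfrac12Z(\Phi'(0,\cdot))-\sum_{x,\xi\in\Q,\ x\xi>0}\sgn(x)\Phi'(x,\xi)q^{x\xi}, \]
where $Z(\phi)$ is the value at $s=0$ of $\sum_{x\in\Q^\times}\sgn(x)\phi(x)|x|^{-s}$. If $\phi$ has period $b$, the positive $x$ contribute $\sum_{0<x\le b}\phi(x)(\frac12-\frac xb)$ to $Z(\phi)$, and the negative $x$ are treated similarly. Suppose that $\Z_\ell^\times$ acts on $\phi$ by a non-trivial character. Then $\phi$ sums to zero over each class of $x/b$ modulo $\Z_{(p)}$, so $Z(\phi)$ is a $\Z_{(p)}$-linear combination of values of $\phi$.

Apply this in each variable to $\Phi(v)=\Phi_\gamma(vh)$. We see that it suffices to prove the stated bounds for the values of the Fourier transform $\Phi'$ in $(y_1,y_2)$. The primes other than $p$ contribute $p$-integral factors to each summand, so we work at $p$.

The $p$-component of $\Phi_{z,a}(vh)$ is cut out by a condition on $v_1$ modulo $p^{r+1}$ and by $v_2\equiv av_1\kappa\bmod p^k$. It is invariant under translation by the $(0,0,y_1,y_2)$ with $y_1\in p^{k+1-j}\Z_p$ and $y_2\equiv a\kappa_{22}y_1\bmod p^k$. These form a lattice of volume $p^{j-2k-1}$, which gives the first bound.

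Now let $r=0$ and let $\gamma=\chi$ be primitive. If $n=0$ there is nothing to prove. Otherwise let $\Lambda_a=\{v\in\Z_p^4:v_2\equiv av_1\kappa\bmod p^n\}$. The $p$-component of $\Phi$ is $\sum_{a\in(\Z/p^n)^\times}\chi_p(a)\mathbf 1_{\Lambda_a}$, since the terms with $p\mid v_1$ cancel by primitivity. Let $\Lambda_a^0=\Lambda_a\cap\{x=0\}$, which has volume $p^{j-2n}$. The transform of $\mathbf 1_{\Lambda_a}$ at $(x,\xi)$ is $p^{j-2n}e(-y\cdot\xi)$ if $\xi$ is in the dual lattice of $\Lambda_a^0$ and there is some $(x,y)\in\Lambda_a$. Otherwise it is zero. This gives the second bound.

Suppose that $j<n$ and $a'\equiv a\bmod p^{n-1}$. Then $\Lambda_{a'}^0=\Lambda_a^0$. The lattices $\Lambda_a$ and $\Lambda_{a'}$ also have the same projection $\{x_2\equiv a\kappa_{11}x_1\bmod p^j\}$, and $p\Lambda_{a'}\subset\Lambda_a$. So their transforms have the same support, and on it their ratio is a $p$-th root of unity. As $\chi_p$ sums to zero over each class modulo $p^{n-1}$, the third bound follows.
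\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
The function $g_\psi$ is integral. Apply \eqref{eq:hodge}, Lemma \ref{lem:eis} and Lemma \ref{lem:trace} to each $\Gamma$-orbit of level structures, and observe that
\[ (j-n)+(j-2n)+(3n-2j)=0. \]
Thus the coordinates of $4p^{2r+2}g_\psi E^{\Phi_\gamma}$ in a $\Z$-basis of $\cO$ satisfy the hypothesis of Lemma \ref{lem:crit}. If $p\nmid M$ and $\gamma$ is a primitive character, so do those of $g_\psi E^{\Phi_\gamma}$. Choose an integer $D_1\geq1$ such that $D_1[\varphi_\psi]$ comes from $H^2(\cX,\cF)\otimes\Z[\psi]$. Since $J_1(mM)/J_1(m)$ divides $MJ_1(M)$, we may take $D_0=4M^5J_1(M)D_1$.
\end{proof}

\section{Integrality of twisted $L$-values}

\begin{theorem}\label{thm:int}
Let $A/\Q$ be a modular abelian surface. There exist $\Omega^+,\Omega^-\in\C^\times$ such that, for every primitive Dirichlet character $\chi$,
\[ \cL^{\mathrm{alg}}(\chi)=\frac{\tau(\chi)^2L(A,\bar\chi,1)}{\Omega^{\chi(-1)}}\in\Z[\chi]. \]
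Moreover $\sigma(\cL^{\mathrm{alg}}(\chi))=\cL^{\mathrm{alg}}(\sigma\chi)$ for all $\sigma\in\operatorname{Aut}(\C)$.
\end{theorem}

\begin{proof}
Fix a sign $\epsilon$. By Theorem \ref{thm:RY} there are non-trivial primitive characters $\psi_1,\psi_2,\psi_3$ of parity $-\epsilon$, with pairwise coprime conductors, whose constants $C_1,C_2,C_3$ are non-zero.

Apply $\sigma\in\operatorname{Aut}(\C)$ to Corollary \ref{cor:period} for $\psi_1$, with $m_2=1$, and compare with the same corollary for $\sigma\psi_1$. We find that $\sigma(\cL(\chi))=c_\sigma\cL(\sigma\chi)$ for all primitive $\chi$ of parity $\epsilon$, with $c_\sigma$ independent of $\chi$. Choose such a $\chi_0$ with $\cL(\chi_0)\ne0$. By independence of characters, there is an integer $a$ for which the sum $\Omega=\sum\chi(a)\cL(\chi)$ over the Galois conjugates $\chi$ of $\chi_0$ is non-zero. Then $\sigma\Omega=c_\sigma\Omega$. So $\cL(\chi)/\Omega$ is Galois-equivariant, and in particular lies in $\Q(\chi)$. The numbers $C_i\Omega$ are algebraic, being combinations of values of $\Theta^{\psi_i}$.

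Let $\chi$ have conductor $m$, and let $p$ be a prime. We claim that $\chi$ satisfies $(*_p)$ with respect to some $\psi_i$. Two of these characters, say $\psi_1$ and $\psi_2$, are unramified at $p$. Let $\ell$ divide the conductor of $\psi_1$. If $\chi$ is unramified at $\ell$ then $\psi_1$ will do, and otherwise $\psi_2$ will.

Now $\cL(\chi)/\Omega=\Theta_m^{\psi_i}(\chi)/(C_i\Omega)$ for each $i$. By Theorem \ref{thm:bound} there is an integer $D_2\ge1$, independent of $\chi$ and $p$, such that $D_2\cL(\chi)/\Omega$ is integral at $p$. We take $\Omega^\epsilon=\Omega/D_2$.
\end{proof}

\section{$p$-adic $L$-functions}

Let $p\nmid N$, and label the reciprocal roots of $P_p$ as $\alpha,\beta,p/\alpha,p/\beta$ in any way. Put $\lambda=\alpha\beta$ and $h=v_p(\lambda)$.

\begin{defn}
Let $\mu_\lambda$ be the linear form on locally constant functions on $\Z_p^\times$ such that, for $\chi$ of conductor $p^c$,
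\[ \mu_\lambda(\chi)=\begin{cases}\lambda^{-c}\,\cL^{\mathrm{alg}}(\chi)&\text{if }c\ge1,\\(1-\alpha^{-1})^2(1-\beta^{-1})^2\,\cL^{\mathrm{alg}}(1)&\text{if }c=0.\end{cases} \]
\end{defn}

\begin{theorem}\label{thm:padic}
We have $v_p(\mu_\lambda(a+p^n\Z_p))\ge-nh-O(1)$, uniformly in $a$ and $n$. If $h<1$, then $\mu_\lambda$ extends uniquely to a locally analytic distribution of order $h$. There is a labelling with $h<1$ unless $A$ is supersingular at $p$.
\end{theorem}

\begin{proof}
The second assertion follows from the first by the theorem of Amice--V\'elu and Vishik \cite{AV75,Vis76}. The third is clear from the Newton polygon.

Suppose $h\ge1$. By Fourier inversion, $\mu_\lambda(a+p^n\Z_p)=J_1(p^n)^{-1}\sum_\chi\bar\chi(a)\mu_\lambda(\chi)$. By Theorem \ref{thm:int}, the characters of conductor $p^c>1$ contribute $\lambda^{-c}$ times a sum of traces from the rings $\Z[\chi]$. For $c\ge3$ these rings contain $\zeta_{p^{c-2}}$, so the traces are divisible by $p^{c-3}$. As $c(1-h)\ge n(1-h)$, the bound follows.

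Suppose $h<1$, so that $\lambda\ne-p$. Fix a sign $\epsilon$. Choose $\psi$ of parity $-\epsilon$, unramified at $p$, with $C\ne0$, and include $p$ in $S$. Every $\bar\Z$-valued function $\gamma$ on $(\Z/p^n)^\times$ then satisfies $(*_p)$. Write $R_p(T)/(1-\lambda T)=\sum_{i=0}^3r_iT^{3-i}$, and for $n\ge1$ put
\[ \mu_n(\gamma)=\frac{\lambda^{-n-3}}{(1+p/\lambda)\,C\,\Omega^\epsilon}\sum_{i=0}^3r_i\,\Theta_{p^{n+i}}(\gamma). \]
By Theorem \ref{thm:bound}, this has valuation at least $-nh-O(1)$. It remains to check that $\mu_n(\chi)=\mu_\lambda(\chi)$ for the characters $\chi$ modulo $p^n$ of parity $\epsilon$. Recall that $\Theta_{p^n}(\chi)=CL^{(p)}(A,\bar\chi,1)\,b_p(0,n)$.

If $\sum_ju_jT^j=Q(T)/R_p(T)$ with $\deg Q\le3$, then $\sum_ir_iu_{j+i}=\lambda^{j+3}Q(1/\lambda)$ for $j\ge0$. At $T_2=1/\lambda$, the numerator of \eqref{eq:weyl} is
\[ (1+p/\lambda)(1-pT_1/\alpha)(1-pT_1/\beta). \]
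For ramified $\chi$ the claim now follows from Lemma \ref{lem:local}(2), on taking $T_1=0$. For $\chi=1$ we use Lemma \ref{lem:local}(3), with $T_1=1/p$ and $T_1=0$. It shows that $\mu_n(1)$ is $L^{(p)}(A,1)/\Omega^+$ times
\[ \frac{(1-1/p)(1-p/\lambda)}{(1-\alpha/p)(1-\beta/p)}+\frac p\lambda=\frac{(1-1/\alpha)(1-1/\beta)}{(1-\alpha/p)(1-\beta/p)}. \]
Since $L^{(p)}(A,1)=P_p(1/p)L(A,1)$, this is the required value.
\end{proof}

\section{Twists of fixed order}

The argument in this section adapts that of Kriz and Nordentoft \cite{KN23}. Call a primitive character $\chi$ \emph{good} if $L(A,\chi,1)\ne0$. By complex conjugation, this is equivalent to $\cL(\chi)\ne0$.

\begin{prop}\label{prop:hor}
Let $\chi_0$ be good, of conductor $m_0$, and let $q>1$ be a power of a prime $p$. Let $\cP$ be a set of primes $\ell\equiv1\bmod2q$, not dividing $Nm_0$, for which $P_\ell(\chi_0(\ell))$ is a $p$-adic unit. Then there are a finite set $\cP_0\subset\cP$ and a product $n_0$ of primes in $\cP_0$ with the following property. For every squarefree product $n>1$ of primes in $\cP\smallsetminus\cP_0$, there is a character $\chi$ of order $q$ and conductor $nn'$, with $n'\mid n_0$, such that $\chi_0\chi$ is good.
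\end{prop}

\begin{proof}
Choose $\psi$ of parity $-\chi_0(-1)$ and conductor prime to $pm_0$, with $C\ne0$. Discard the divisors of $M$ from $\cP$. Consider groups $\Xi\cong(\Z/q)^k$ of characters ramified only in $\cP$, such that $\chi_0\chi$ is good for no $\chi\in\Xi$ of order $q$. The trivial group is one of these. All characters in such a group are even.

We claim that $k$ is bounded. Let $n_0$ be the least common multiple of the conductors in $\Xi$, and put $m=m_0n_0$. The dual group $\hat\Xi$ is a quotient of $(\Z/m)^\times$. For $g\in\hat\Xi$ let $\vartheta(g)=\Theta_m(\chi_0\mathbf 1_g)$, where $\mathbf 1_g$ is the characteristic function of the fibre over $g$. Condition $(*_p)$ holds at any prime dividing the conductor of $\psi$. So $v_p(\vartheta(g))\ge-v_p(p^2D_0)$ by Theorem \ref{thm:bound}.

By Corollary \ref{cor:period}, the Fourier transform of $\vartheta$ is supported on $\Xi[q/p]$. Hence $\vartheta$ is invariant under a subgroup of order $p^k$, and
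\[ v_p(\Theta_m(\chi_0))=v_p\Big(\sum_g\vartheta(g)\Big)\ge k-v_p(p^2D_0). \]
By the same corollary, $\Theta_m(\chi_0)$ is a $p$-adic unit times the fixed non-zero number $C\cL(\chi_0)$. This proves the claim.

Take $\Xi$ with $k$ maximal, and let $\cP_0$ consist of the discarded primes and the divisors of $n_0$. Given $n$, let $\chi_n$ be a product of characters of order $q$, one modulo each prime factor of $n$. By maximality, $\Xi\times\langle\chi_n\rangle$ contains a $\chi$ of order $q$ with $\chi_0\chi$ good, and necessarily $\chi\notin\Xi$. Every non-trivial power of $\chi_n$ has conductor $n$, so $\chi$ is as required.
\end{proof}

\begin{theorem}\label{thm:order}
Let $A/\Q$ be a modular abelian surface. There is an integer $d_0\geq1$, depending only on $A$, with the following property. Let $d\ge2$, and suppose that either
\begin{enumerate}
\item $L(A,1)\ne0$, and for some prime $p\mid d$ there is an element of $\Gal(\bar\Q/\Q(\mu_{p^\infty}))$ with no non-zero fixed point on $A[p]$; or
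\item $d$ is a multiple of $d_0$.
\end{enumerate}
Then there is $\delta>0$ such that
\[ \#\{\chi\text{ primitive of order }d\text{ and conductor}\le x:\ L(A,\chi,1)\ne0\}\gg\frac x{(\log x)^{1-\delta}}. \]
\end{theorem}

\begin{proof}
If $\cP$ is a Chebotarev set of density $\delta>0$, the number of integers $n\le x$ as in Proposition \ref{prop:hor} is $\gg x/(\log x)^{1-\delta}$; see \cite[\S2]{Ser76}. Such a set exists in two situations.
\begin{itemize}
\item[(a)] Suppose $\chi_0=1$ and $p$ is as in (1). Take the primes whose Frobenius in $\Q(A[p],\mu_{2q})$ is conjugate to the given element. For these, $p\nmid P_\ell(1)$.
\item[(b)] Suppose the part of $\chi_0$ of order prime to $p$ is ramified at some prime not dividing $Np$. Then it remains non-trivial over $\Q(A[p],\mu_{2q})$. Take the primes which split completely in this field and at which that part is non-trivial. For these, $P_\ell(\chi_0(\ell))\equiv(1-\chi_0(\ell))^4$ modulo $p$, and this is a unit.
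\end{itemize}

In case (1), apply Proposition \ref{prop:hor} to $\chi_0=1$ and the $p$-part of $d$, using (a). If $d$ is a power of $p$ we are done. Otherwise choose one of the resulting characters which is ramified at a prime not dividing $Nd$. Then apply the proposition to each remaining prime power exactly dividing $d$ in turn, using (b). The successive factors have coprime conductors, so the final characters have order $d$. The last step gives the required number of them.

For (2), Theorem \ref{thm:RY} provides a good $\chi_0\ne1$ of conductor prime to $N$. Let $p_1$ be a prime dividing neither its order nor its conductor. By (b), there is a character $\chi_1$ of order $p_1$, ramified at two or more primes, such that $\chi_0\chi_1$ is good; these primes divide neither $N$ nor the conductor of $\chi_0$. Then $\chi_0\chi_1$ satisfies (b) for every $p$. Let $d_0$ be its order. If $d_0\mid d$, we start from $\chi_0\chi_1$ and apply the proposition to each prime power exactly dividing $d$. The resulting characters have order $\operatorname{lcm}(d_0,d)=d$.
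\end{proof}

\subsubsection*{Remark}
The Galois condition in (1) holds whenever the image of the mod $p$ representation contains $\mathrm{Sp}_4(\mathbb F_p)$. Indeed, the commutator subgroup then contains $-1$ if $p$ is odd, and an element of order $5$ if $p=2$. Taking $p=3$ gives the statement about cubic twists in the introduction.

\end{document}
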